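\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\sP}{\mathscr P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Large divisors of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

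\begin{abstract}
For an irreducible polynomial $F$ of degree $g\ge2$, let $H_F(x,y,z)$ count the $n\le x$ such that some divisor of $F(n)$ lies in $(y,z]$. Ford and Qian found its order of magnitude for $y\le x^{1-\delta}$ and conjectured that the same order persists up to $y=x^{g-\delta}$. We pass $y=x$ by a fixed power. For every $F$ we prove the conjectured lower bound when $y\le x^{1+c}$ or $x^{g-1-c}\le y\le x^{g-\delta}$, where $c=c(g)>0$, and for $z=2y$ we prove the conjectured upper bound on average over all $y$. For cubic $F$ we obtain the exact order at every $y$ in these two ranges. For quadratic $F$ we prove the whole conjecture.
\end{abstract}

\maketitle

\section{\bf Introduction}

Fix an irreducible polynomial $F\in\ZZ[t]$ of degree $g\ge2$, and write $H_F(x,y,z)$ for the number of positive integers $n\le x$ such that some divisor of $F(n)$ lies in $(y,z]$. With $n$ in place of $F(n)$ one has the classical function $H(x,y,z)$. Let
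\[
\eps(y,z)=\lim_{x\to\infty}\frac{H(x,y,z)}x .
\]
Ford \cite{Ford} found the order of $H(x,y,z)$ in all ranges. His theorem shows that $H(x,y,z)\asymp x\,\eps(y,z)$ for large $y\le x^{1-\delta}$ and $z\ge y+1$, that $\eps(y,y^2)\asymp1$, and that
\be\label{ford}
\eps(y,2y)\asymp\frac1{(\log y)^{\cE}(\log\log y)^{3/2}},\qquad
\cE=1-\frac{1+\log\log2}{\log2}=0.08607\ldots.
\ee

Erd\H os and Schinzel \cite{ErS} were led to $H_F(x,x/2,x)$ by Chebyshev's problem on the largest prime factor of $\prod_{n\le x}F(n)$. For the same purpose, Tenenbaum \cite{T2} proved that
\be\label{ten}
H_F(x,x/2,x)\gg x/(\log x)^{\log4-1+o(1)} .
\ee
Chebyshev's problem has since advanced through exponential sums. A prime factor exceeding $x^{1+c}$ was found for $t^3+2$ by Heath-Brown \cite{HB1}, for monic cubics by Ermoshin \cite{Erm}, for monic cyclic and dihedral quartics by Dartyge and Maynard \cite{DM}, and in every degree by Hu \cite{Hu} and by Lee \cite{Lee}.

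For $y\le x^{1-\delta}$, Tenenbaum \cite{T1} estimated $H_F(x,y,z)$ to within a factor $(\log y)^{o(1)}$, and Ford and Qian \cite{FQ} removed that factor. Throughout, $\delta>0$ and $C>1$ are fixed, $y_0=y_0(F,\delta,C)$ is large, and
\be\label{yz}
y\ge y_0,\qquad y+y/\log^Cy\le z\le y^2 .
\ee

\medskip
\noindent{\bf Theorem FQ.} {\it If \eqref{yz} holds and $y\le x^{1-\delta}$, then
\[
H_F(x,y,z)\ll x\,\eps(y,z)\ll H_F(x,y,z)-H_F(x/2,y,z).
\]}

If $F(n)$ factors like a random integer of size $x^g$, nothing should change at $y=x$. Accordingly, Ford and Qian conjectured that $H_F(x,y,2y)\asymp x\,\eps(y,2y)$ in a longer range, and they proposed $y\le x^{g-\delta}$. Once $y$ exceeds $x$ by a power, however, the problem is of a different kind. Almost no integer in $(y,z]$ then divides any of $F(1),\dots,F(\lfloor x\rfloor)$, and one must know how often a root of $F$ is exceptionally small compared with its modulus. We treat the ranges
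\be\label{range}
y\le x^{1+c}\qquad\text{or}\qquad x^{g-1-c}\le y\le x^{g-\delta}.
\ee

\begin{theorem}\label{thm:lower}
Let $F\in\ZZ[t]$ be irreducible of degree $g\ge2$. There is a constant $c=c(g)>0$ such that, uniformly under \eqref{yz} and \eqref{range},
\[
H_F(x,y,z)-H_F(x/2,y,z)\gg x\,\eps(y,z).
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
Let $F\in\ZZ[t]$ be irreducible of degree $2$ or $3$. There is an absolute constant $c>0$ such that, uniformly under \eqref{yz} and \eqref{range},
\[
H_F(x,y,z)\asymp x\,\eps(y,z).
\]
\end{theorem}

\begin{theorem}\label{thm:average}
Let $F\in\ZZ[t]$ be irreducible of degree $g\ge2$. For large $x$,
\[
\int_1^\infty H_F(x,y,2y)\,\frac{dy}y\ll\frac{x\log x}{(\log x)^{\cE}(\log\log x)^{3/2}} .
\]
\end{theorem}

The two ranges in \eqref{range} overlap when $g=2$. From \eqref{ford} and Markov's inequality we therefore get the following.

\begin{corollary}
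We have
\[
H_F(x,y,2y)\asymp\frac{x}{(\log y)^{\cE}(\log\log y)^{3/2}}
\]
for $y_0\le y\le x^{2-\delta}$ if $g=2$, and for all $y\ge y_0$ in \eqref{range} if $g=3$. For arbitrary $g$ the same holds for all $y\in[x,x^{1+c}]$ outside a set of logarithmic measure at most $\delta\log x$.
\end{corollary}

At $y=x/2$, Theorem \ref{thm:lower} replaces the exponent $\log4-1=0.386\ldots$ in \eqref{ten} by $\cE$. We fall short of the full conjecture in two respects. For $g\ge3$ we have no lower bound between the two ranges \eqref{range}. Also, the upper bound is proved only on average in that gap, and only on average for $y>x^{1-\delta}$ when $g\ge4$.

For the lower bound, proved in Section \ref{sec:lower}, we are free to use divisors of a convenient shape. We take the moduli of Lee \cite{Lee}, extend his estimate to arithmetic progressions so that it can be combined with a sieve, and attach a small factor as in \cite{Ford,FQ}.

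An upper bound has to account for every divisor, including the primes in $(y,z]$. In Section \ref{sec:upper} we reduce it to a power saving in the Weyl sums for the roots of $F$, taken over all moduli. Hooley obtained such a saving for $t^2+a$ in \cite{H63}, and a logarithmic saving in every degree in \cite{H64}. His treatment \cite{H78} of $t^3+2$ assumes a conjecture on short Kloosterman sums. Heath-Brown \cite{HB1} avoided that conjecture by keeping only terms for which the Kloosterman sum has a well factorable modulus, but we cannot discard any terms. In Section \ref{sec:weyl} we show that the factorable terms, suitably weighted, reproduce the entire sum with a power saving. Choosing convenient moduli by a variance estimate is an idea familiar from the Tur\'an--Kubilius inequality and from Jutila's circle method \cite{Jut}. Theorems \ref{thm:lower} and \ref{thm:upper} are deduced in Section \ref{sec:end}.

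\section{Preliminaries}

\subsection{Notation}
The letters $p$ and $\ell$ denote primes. Implied constants may depend on $F$, $\delta$ and $C$, and $x$ is large in terms of these. We write $e(t)=e^{2\pi it}$, and a bar in the numerator of a fraction denotes an inverse modulo the denominator. The norm of a vector is the maximum norm. A vector of $\ZZ^k$ is primitive if its coordinates are coprime.

Let $P^+(n)$ be the largest prime factor of $n$, and let $\sP(s,t)$ be the set of squarefree integers with all prime factors in $(s,t]$. We write $t\mid k^\infty$ if all primes dividing $t$ divide $k$.

We may suppose that the leading coefficient $f_0$ of $F$ is positive. Let $r$ be a root of $F$, and put $\vartheta=f_0r$ and $\KK=\QQ(\vartheta)$. With $D_F$ the discriminant of $F$, put
\[
D=10gf_0D_F^2,\qquad Q=\prod_{p\le D}p .
\]
Let $\rho(m)$ be the number of roots of $F$ modulo $m$. Then $\rho(p^k)\ll1$ always, and $\rho(p^k)=\rho(p)\le g$ for $p>D$; see \cite[\S2.1]{FQ}. Put
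\[
\Pi(k)=\sum_{t\mid k^\infty}\frac{\rho(t)}t .
\]

For $y,\eta>0$ and a positive integer $a$, define
\[
\cJ(a)=\bigcup_{t\mid a}\Big(\frac yt,\frac{e^\eta y}t\Big],\qquad
L(a;\eta)=\int_{\cJ(a)}\frac{dt}t .
\]
The set $\cJ(a)$ consists of at most $\tau(a)$ disjoint intervals, each of logarithmic length at least $\eta$. The number $L(a;\eta)$ does not depend on $y$, and is the function introduced in \cite{Ford}. Finally, let
\[
S(w;\eta)=\sum_{a\in\sP(D,w)}\frac{L(a;\eta)\rho(a)}a,\qquad V(\eta)=\frac{S(x;\eta)}{\log^2x}.
\]

\subsection{Background lemmata}

\begin{lemma}\label{lem:rho}
{\rm(i)} For certain constants $c_1$ and $c_2>0$,
\[
\sum_{p\le w}\frac{\rho(p)}p=\log\log w+c_1+O\big(e^{-c_2\sqrt{\log w}}\big).
\]
{\rm(ii)} Let $g\le3$. There is a constant $A_F$ such that, whenever $Q\mid k$,
\[
\sum_{b\le B,\ (b,k)=1}\rho(b)=\frac{A_F}{\Pi(k)}B+O\big(k^{o(1)}B^{3/4}\big).
\]
\end{lemma}

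\begin{proof}
Part (i) is a form of the prime ideal theorem \cite[Lemma 2.1]{FQ}. In (ii), the generating series is $\zeta_\KK(s)$ times an Euler product whose factors are $1+O(|p^{-2s}|)$ for $p\nmid k$ and $1+O(|p^{-s}|)$ for $p\mid k$. The Dirichlet series of that product converges absolutely at $s=3/4$, to a sum $O(k^{o(1)})$. Now use Weber's count of the ideals of norm at most $B$, which has error $O(B^{1-1/g})$.
\end{proof}

The next statement is the fundamental lemma of the sieve \cite[Chapter 6]{IK}. For the upper bound, one sifts only by the primes up to $w^{1/s_0}$.

\begin{lemma}\label{lem:sieve}
Let $\mathcal P$ be a set of primes in $(D,w]$. Suppose that a finite sequence has $\omega(d)Y+r_d$ terms divisible by $d$, for each product $d$ of distinct primes of $\mathcal P$. Here $Y\ge0$, $\omega$ is multiplicative and $0\le\omega(p)\le2g/p$. Let $N$ be the number of terms with no prime factor in $\mathcal P$, and let $N_0=Y\prod_{p\in\mathcal P}(1-\omega(p))$. Then, for some $s_0=s_0(g)$,
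\[
N\ll N_0+\sum_{d\le X}|r_d|\quad(X\ge w),\qquad
N\ge\frac{N_0}2-\sum_{d\le X}|r_d|\quad(X\ge w^{s_0}).
\]
\end{lemma}

\begin{lemma}\label{lem:S}
{\rm(i)} $L(ab;\eta)\le\tau(b)L(a;\eta)$ and $L(a;2\eta)\le2L(a;\eta)$.

{\rm(ii)} $\eta\le S(w;\eta)\le S(w^2;\eta)\ll S(w;\eta)$ for $w\ge2$.

{\rm(iii)} For $\lambda\ge1$ and $w\ge e^{4\lambda}$,
\[
\sum_{P^+(a)\le w}\frac{L(a;\eta)\rho(a)}a\,a^{\lambda/\log w}\prod_{p\mid a}\Big(1+\frac\lambda p\Big)\ll_\lambda S(w;\eta).
\]

{\rm(iv)} For large $y$ and $(\log y)^{-C}\le\eta\le\log y$, we have $S(y;\eta)\asymp\eps(y,e^\eta y)\log^2y$.
\end{lemma}

\begin{proof}
Part (i) is clear from the definition. It gives (ii), because the product of $1+2\rho(p)/p$ over $w<p\le w^2$ is bounded.

For (iii), write $a=a_0a_1$, where $a_1$ is the product of the primes $p>D$ with $p\,\|\,a$. By (i) and the inequality $\lambda/\log w\le1/4$, the sum over $a_0$ contributes a bounded factor. The extra weight attached to $a_1$ equals $\sum_{t\mid a_1}\gamma(t)$, where $\gamma$ is multiplicative and
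\[
0\le\gamma(p)\ll_\lambda\frac{\log p}{\log w}+\frac1p .
\]
By (i) again, the sum over $a_1$ is at most $S(w;\eta)\prod_{p\le w}(1+2\rho(p)\gamma(p)/p)$, and this product is bounded.

Let $z=e^\eta y$, and let $x$ be large in terms of $y$. Proposition 3.1 of \cite{FQ} gives $H_F(x,y,z)\gg xS(z;\eta)/\log^2y$. Proposition 4.1 of \cite{FQ} states that
\[
H_F(x,y,z)\ll\frac x{\log^2y}\sum_{a\in\sP(10gD_F^2,z)}\frac{L(a;\eta)\rho(a)}a\prod_{p\mid a}\Big(1-\frac{\rho(p)}p\Big)^{-1},
\]
and the sum is $\ll S(z;\eta)$ by (iii). Now (iv) follows from (ii) and Theorem FQ.
\end{proof}

We need a simple version of Heath-Brown's $q$-analogue of van der Corput's method \cite{HB1}.

\begin{lemma}\label{lem:vdc}
Fix $s\ge0$ and $0<\kappa\le1/4$. Let $K^\kappa\le\ell\le K^{1/4}$ and $\iota\in\{1,2\}$. Let $\Phi_0,\dots,\Phi_s$ be functions on $\ZZ$ of modulus at most $1$, with the following properties.

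{\rm(a)} For $i\ge1$, $\Phi_i$ has a period $q_i\le K^{1/2}$ with $\ell\nmid q_i$.

{\rm(b)} $\Phi_0$ has period $\ell^\iota$, and $\Phi_0(k)=e\big(P_1(k)\overline{P_2(k)}/\ell^\iota\big)$ when $\ell\nmid P_2(k)$. Here $P_1,P_2\in\ZZ[t]$ have degree at most $g$, and $P_1/P_2$ reduces modulo $\ell$ to a rational function that is not a polynomial.

Then, for every interval $J$ of length at most $K$,
\[
\sum_{k\in J}\Phi_0(k)\cdots\Phi_s(k)\ll_{s,\kappa}K^{1-\kappa/2^{s+1}} .
\]
\end{lemma}

\begin{proof}
Let $H=\lfloor K^\kappa\rfloor$, and write $\Delta_t\Phi(k)$ for the product of $\Phi(k+t)$ and the complex conjugate of $\Phi(k)$. Replace $k$ by $k+hq_s$, average over $1\le h\le H$, and apply Cauchy's inequality. This removes $\Phi_s$ and differences the other factors, which keep their periods. After $s$ such steps,
\[
\Big|\frac1K\sum_{k\in J}\Phi_0(k)\cdots\Phi_s(k)\Big|^{2^s}\ll\frac1H+\max\Big|\frac1K\sum_{k\in J'}\Delta_{h_1q_1}\cdots\Delta_{h_sq_s}\Phi_0(k)\Big|,
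\]
where the maximum is over $0<h_i<H$ and intervals $J'\subset J$.

A nonempty set of fewer than $\ell$ points of $\overline{\mathbb F}_\ell$ is not invariant under a nonzero translation. Since $\ell\nmid h_iq_i$, the differenced rational function therefore still has a finite pole modulo $\ell$, of bounded order. If $\iota=1$, the sum over a period is $O(\ell^{1/2})$ by Weil's bound. If $\iota=2$, the sum over a period within a class modulo $\ell$ vanishes, except at the $O(1)$ zeros of the derivative or of a denominator. The complete sum is then $O(\ell)$. In both cases the maximum is $\ll\ell^{-1/2}+\ell^2/K\ll K^{-\kappa/2}$.
\end{proof}

For positive integers $h,q$, an integer $n_0$ and $(b,q)=1$, put
\[
W(b)=\sum_{\substack{\nu\bmod qb\\ \nu\equiv n_0\ (\mathrm{mod}\ q),\ b\mid F(\nu)}}e\Big(\frac{h\nu}{qb}\Big).
\]
Let $0<\sigma\le1/4$. We call a set $\cB$ of positive integers \emph{$\sigma$-regular} if
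\be\label{regular}
\sum_{\substack{b\in\cB,\ (b,q)=1\\ B<b\le B'}}W(b)\ll Bx^{-5\sigma}
\ee
uniformly for $x^{1-2\sigma}\le B\le x^{1+\sigma}$, $B'\le2B$, $h,q\le x^{3\sigma}$ and all $n_0$. This property persists when $\sigma$ is decreased.

\begin{lemma}\label{lem:level}
Let $\cB$ be $\sigma$-regular and $q\le x^\sigma$. For all intervals $I\subset(0,x]$ and $J\subset(0,x^{1+\sigma}]$,
\[
\sum_{\substack{b\in\cB\cap J\\(b,q)=1}}\Big(\#\{n\in I:\ n\equiv n_0\ (\mathrm{mod}\ q),\ b\mid F(n)\}-\frac{|I|\rho(b)}{qb}\Big)\ll x^{1-\sigma}.
\]
\end{lemma}

\begin{proof}
Each term is $O(\rho(b))$, so we may suppose that $b>x^{1-2\sigma}$. We may also take $I=(x_1,x_2]$. With $\psi(t)=t-\lfloor t\rfloor-\frac12$, each class $\nu$ modulo $qb$ contributes
\[
\psi\Big(\frac{x_1-\nu}{qb}\Big)-\psi\Big(\frac{x_2-\nu}{qb}\Big).
\]
Apply the Erd\H os--Tur\'an inequality to a block $B<b\le B'\le2B$, and remove the factor $e(hx_i/qb)$ by partial summation. The block contributes
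\[
\ll Bx^{-3\sigma+o(1)}+\sum_{h\le x^{3\sigma}}\frac1h\Big(1+\frac{hx}B\Big)Bx^{-5\sigma}\ll x^{1-2\sigma+o(1)} .\qedhere
\]
\end{proof}

\section{Lower bound}\label{sec:lower}

Let $N(I;y,\eta)$ be the number of $n$ in an interval $I$ for which $F(n)$ has a divisor in $(y,e^\eta y]$. In this section and the next we assume that
\be\label{local}
\begin{gathered}
I\subset(0,x],\qquad |I|\ge x/\log^Cx,\\
x^\delta\le y\le x^{1+\sigma/2},\qquad (\log x)^{-C}\le\eta\le\tfrac12\sigma\log x .
\end{gathered}
\ee
By Lemma \ref{lem:S} (ii), $|I|V(\eta)\ge x/(\log x)^{2C+2}$. Errors of size $x\exp(-c'\sqrt{\log x})$, with $c'>0$ fixed, are therefore negligible.

\begin{proposition}\label{prop:lower}
For all sufficiently small $\sigma>0$, in terms of $g$, the conditions \eqref{local} imply $N(I;y,\eta)\gg|I|V(\eta)$.
\end{proposition}

Put $s=4g^2$ and $Z=y^{1/(s+6g)}$. In this section $R$ runs over the products of $s$ distinct primes from $(Z,Z^{1+1/s}]$, and
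\[
\cB=\{pR:\ y/Z<pR\le yZ\}.
\]
For $pR\in\cB$ we have $Z^{6g-2}<p<Z^{6g+1}$, so the factorization is unique. The proof of the next lemma is that of Lee \cite[\S3]{Lee}, with the progression modulo $q$ added.

\begin{lemma}\label{lem:lee}
The set $\cB$ is $\sigma$-regular for some $\sigma=\sigma(g)>0$.
\end{lemma}

\begin{proof}
If the sum in \eqref{regular} is not empty, then $Z^{s+6g+1}\ge x^{1/2}$. So we may assume that $h,q\le Z$, and it suffices to save a power of $Z$ whose exponent depends only on $g$. Split the sum into ranges $A^g<p\le2A^g$ and $Y<R\le2Y$. Then
\[
Z^5/2\le A\le Z^{13/2},\qquad Y\ge A^{g^2/2}.
\]
We may remove the conditions on the size of $pR$ at the cost of a logarithm and of unimodular coefficients attached to $p$ and to $R$ \cite[Lemma 13.11]{IK}. The estimates below hold for any such coefficients.

Let $\nu_p$ be a root of $F$ modulo $p$. By the box principle, the kernel of the homomorphism $\ZZ[\vartheta]\to\mathbb F_p$, $\vartheta\mapsto f_0\nu_p$, contains a nonzero element
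\[
k+\beta,\qquad\beta=\sum_{i=1}^{g-1}b_i\vartheta^i,\qquad |k|,|b_i|\le2A .
\]
Fix one for each pair $(p,\nu_p)$, and let $P(t)=N_{\KK/\QQ}(t+\beta)$. Then $P(k)=jp$ with $0<|j|\ll1$. In particular $P(k)$ is not a perfect power, so $\beta$ generates $\KK$.

Let $E_0=[\ZZ[\vartheta]:\ZZ[\beta]]$ and $E=f_0E_0$. The coordinates of $\beta^i$ are $O(A^i)$. So Cramer's rule gives $G\in\ZZ[t]$, of degree less than $g$, with
\[
E_0\vartheta=G(-\beta),\qquad E+|G(k)|\ll A^{g(g-1)/2}.
\]
Thus $E\nu_p\equiv G(k)\pmod p$. The objects $P$, $E$ and $G$ depend only on $\beta$.

Each $E$ has $O(1)$ prime factors above $Z$. The terms with $(pR,E)>1$ therefore contribute $O(A^{g-1}Y+A^gY/Z)$, and we discard them. In the remaining terms, the triple $(\beta,j,k)$ determines $(p,\nu_p)$.

Let $\nu$ be congruent to $n_0$, $\nu_p$ and a root $\nu_R$, modulo $q$, $p$ and $R$ respectively. Then $(E\nu-G(k))/p$ is an integer. Computing it modulo $Eq$ and modulo $R$, we obtain
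\[
e\Big(\frac{h\nu}{qpR}\Big)=e\Big(\frac{h\,\overline{pR}\,(En_0-G(k))}{Eq}\Big)\Phi_{R,\nu_R}(k)+O(1/A),
\]
where
\[
\Phi_{R,\nu_R}(k)=e\Big(\frac{hj\,(E\nu_R-G(k))\,\overline{EqP(k)}}R\Big).
\]
We set $\Phi_{R,\nu_R}(k)=0$ if $(P(k),R)>1$. Fix $\beta$, $j$ and the class of $R$ modulo $Eq$. The first exponential then depends only on $k$. The class contains $O(Y')$ pairs $(R,\nu_R)$, where $Y'=Y/(Eq)\gg A^{1/2}$. By Cauchy's inequality, the square of the corresponding part of our sum is
\be\label{lee-cs}
\ll A\sum_{R,\nu_R}\ \sum_{R',\nu_{R'}}\Big|\sum_{|k|\le2A}\Phi_{R,\nu_R}(k)\overline{\Phi_{R',\nu_{R'}}(k)}\Big| .
\ee

If $R\ne R'$, choose a prime $\ell\mid R$ with $\ell\nmid R'$. The polynomial $E\nu_R-G(t)$ is nonzero modulo $\ell$, since otherwise $E_0\vartheta\in\ZZ+\ell\ZZ[\vartheta]$, although $\ell\nmid E_0$. Its degree is less than that of the monic polynomial $P$, so the quotient of the two is not a polynomial modulo $\ell$. The summand in \eqref{lee-cs} is a product of at most $2s$ functions with distinct prime periods. Hence Lemma \ref{lem:vdc} applies with $K=5A$, $\kappa=1/7$ and $\iota=1$. The inner sum is $O(A^{1-\kappa'})$, where $0<\kappa'=\kappa'(g)<1/2$.

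So \eqref{lee-cs} is $\ll A^2Y'+A^{2-\kappa'}Y'^2\ll A^{2-\kappa'}Y'^2$. Take the square root, and sum over the $Eq$ classes and the $O(A^{g-1})$ pairs $(\beta,j)$. The total is $O(A^{g-\kappa'/2}Y)$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $X=\min(Z,x^{\sigma/4})$. Since $\log X\asymp\log x$, Lemma \ref{lem:S} (i) allows us to assume that $\eta\le\log X$. Let $w=X^{1/s_1}$, where $s_1\ge s_0$ is a large constant.

We count the triples $(n,a,b)$ with
\[
n\in I,\quad a\in\sP(D,w),\quad a\le X,\quad b\in\cB\cap\cJ(a),\quad ab\mid F(n),
\]
such that every prime factor of $F(n)$ in $(D,w]$ divides $a$. For each of them, $F(n)$ has a divisor in $(y,e^\eta y]$. Moreover $n$ determines $a$, and it leaves $O(1)$ choices for $b$, because $F(n)$ has $O(1)$ prime factors above $Z$.

Note that $\cJ(a)$ lies in $(y/Z,yZ]$ and in $(0,x^{1+\sigma}]$. Apply Lemma \ref{lem:rho} (i), first to $p$ with $R$ fixed, and then to the prime factors of $R$. This gives
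\[
\mu_a:=\sum_{b\in\cB\cap\cJ(a)}\frac{\rho(b)}b\gg\frac{L(a;\eta)}{\log x}.
\]
Fix $a$, and let $d\in\sP(D,w)$ with $d\le X$ and $(d,a)=1$. By Lemmas \ref{lem:level} and \ref{lem:lee} with $q=ad$, the number of pairs $n\in I$, $b\in\cB\cap\cJ(a)$ with $abd\mid F(n)$ is
\[
|I|\frac{\rho(a)}a\frac{\rho(d)}d\mu_a+O(x^{1-\sigma+o(1)}).
\]
Lemma \ref{lem:sieve} now yields
\[
N(I;y,\eta)\gg\frac{|I|}{\log^2x}\sum_{\substack{a\in\sP(D,w)\\ a\le X}}\frac{L(a;\eta)\rho(a)}a+O(x^{1-\sigma/3}).
\]
By Lemma \ref{lem:S} (iii) with $\lambda=1$, the terms of $S(w;\eta)$ with $a>X$ add up to $O(e^{-s_1}S(w;\eta))$. For large $s_1$ the last sum is therefore at least $S(w;\eta)/2$, which is $\gg S(x;\eta)$.
\end{proof}

\section{The upper bound, Part I}\label{sec:upper}

\begin{proposition}\label{prop:upper}
Let $g\le3$, and suppose that the set of integers coprime to $Q$ is $\sigma$-regular. Then \eqref{local} implies $N(I;y,\eta)\ll|I|V(\eta)$.
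\end{proposition}

The hypothesis will be verified in Section \ref{sec:weyl}.

\subsection{Separating the small prime factors}
We use a decomposition going back to Erd\H os \cite{Er}, which is valid for every $g$. Let $X\le x^{1/3}$ be a fixed positive power of $x$, and put $w_0=\exp(\sqrt{\log x})$. Apart from $O(X)$ integers $n$, we have $F(n)>X$. Write $F(n)=p_1p_2\cdots$ with $p_1\le p_2\le\cdots$, and let $a=p_1\cdots p_i$ be the longest initial product not exceeding $X$.

We discard the $O(x/w_0)$ integers $n\le x$ for which $p^2\mid F(n)$ for some $p\in(w_0,X]$. We also discard those with $p_{i+1}\le w_0$. By Rankin's trick, their number is
\[
\ll x\sum_{\substack{a>X/w_0\\P^+(a)\le w_0}}\frac{\rho(a)}a\ll x\,X^{-1/\log w_0}(\log x)^{O(1)},
\]
which is negligible. For the other $n$, the integers $a$ and $F(n)/a$ are coprime.

Put $w_j=X^{1/2^j}$ for $j\ge1$, and take the least $j\ge1$ with $w_j<p_{i+1}$. Then $w_j\ge w_0^{1/2}$, all prime factors of $F(n)/a$ exceed $w_j$, and
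\be\label{a-cond}
a\le X,\qquad P^+(a)\le w_j^2,\qquad a>X^{1/2}\ \text{ if } j\ge2 .
\ee
Let $\sum^{(j)}$ denote a sum over the $a$ satisfying \eqref{a-cond}. For fixed $\lambda\ge4g$, Lemma \ref{lem:S} (iii) with $w=w_j^2$ gives
\be\label{rankin}
{\sum}^{(j)}\frac{L(a;\eta)\rho(a)}a\prod_{p\mid a}\Big(1+\frac{4g}p\Big)\ll_\lambda\exp(-\lambda2^{j-2})\,S(x;\eta).
\ee

\begin{proof}[Proof of Theorem \ref{thm:average}]
Take $X=x^{1/3}$ and $\eta=\log2$. The integral is at most $\sum_{n\le x}L(|F(n)|;\eta)$. Each term is $O(\log x)$, so the discarded $n$ may be ignored. For the others,
\[
L(F(n);\eta)\le\tau(F(n)/a)L(a;\eta)\le\exp(O(2^j))L(a;\eta).
\]
By Lemma \ref{lem:sieve}, the number of $n\le x$ that give a particular pair $(j,a)$ is
\[
\ll\frac{2^jx}{\log x}\,\frac{\rho(a)}a\prod_{p\mid a}\Big(1+\frac{4g}p\Big).
\]
Apply \eqref{rankin} with a large $\lambda$ and sum over $j$. The total is $\ll xS(x;\eta)/\log x$. Lemma \ref{lem:S} (iv) and \eqref{ford} complete the proof.
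\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}
Take $X=x^{\min(\sigma,\delta)/60}$. If $n$ is not discarded and $F(n)$ has a divisor in $(y,e^\eta y]$, then $F(n)/a$ has a divisor $b\in\cJ(a)$, and $(b,aQ)=1$. So we fix $j$ and $a$ as in \eqref{a-cond}, and consider the pairs
\[
(n,b):\qquad n\in I,\quad b\in\cJ(a),\quad(b,aQ)=1,\quad ab\mid F(n).
\]
We must bound the number $N(j,a)$ of these pairs for which $F(n)$ has no prime factor $p\in(D,w_j]$ with $p\nmid a$.

Let $d\in\sP(D,w_j)$, with $d\le X$ and $(d,a)=1$, and let $N_d$ be the number of pairs with $d\mid F(n)$. Write $b=b_1b_2$, where $b_1\mid d^\infty$ and $(b_2,d)=1$. Rankin's trick gives
\be\label{tail}
\sum_{t\mid d^\infty,\ t>X^{10}}\frac{\rho(t)}t\le X^{-5}\sum_{t\mid d^\infty}\frac{\rho(t)}{t^{1/2}}\ll x^{o(1)}X^{-5}.
\ee
If $b_1>X^{10}$, then $F(n)$ has a divisor $t\mid d^\infty$ in $(X^{10},X^{11}]$. Since $\tau(|F(n)|)\le x^{o(1)}$, there are $O(x^{1+o(1)}X^{-5})$ such pairs.

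For $b_1\le X^{10}$, apply Lemma \ref{lem:level} to the sum over $b_2$, with $q=a[b_1,d]\le X^{12}$ and with $n_0$ running over the roots of $F$ modulo $q$. Here $b_2>yX^{-11}\ge X^{49}$. So Lemma \ref{lem:rho} (ii) and partial summation give
\[
\sum_{\substack{b_1b_2\in\cJ(a)\\(b_2,adQ)=1}}\frac{\rho(b_2)}{b_2}=\frac{A_FL(a;\eta)}{\Pi(aQ)\Pi(d)}+O(x^{o(1)}X^{-12}).
\]
Sum over $b_1$, and complete that sum using \eqref{tail}. We find that
\[
N_d=\omega(d)\,|I|\,\frac{A_F\rho(a)L(a;\eta)}{a\,\Pi(aQ)}+O(x^{1+o(1)}X^{-5}),
\]
where
\[
\omega(d)=\frac1{\Pi(d)}\sum_{b_1\mid d^\infty}\frac{\rho([b_1,d])}{[b_1,d]} .
\]
The function $\omega$ is multiplicative, $0\le\omega(p)\le2g/p$, and
\[
1-\omega(p)=\frac{1-\rho(p)/p}{\Pi(p)}=1-\frac{2\rho(p)}p+O(p^{-2}).
\]
Lemmas \ref{lem:sieve} and \ref{lem:rho} (i) therefore give
\[
N(j,a)\ll\frac{4^j|I|}{\log^2x}\,\frac{L(a;\eta)\rho(a)}a\prod_{p\mid a}\Big(1+\frac{4g}p\Big)+x^{1+o(1)}X^{-4}.
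\]
Summing over $a$ by \eqref{rankin}, and then over $j$, proves the proposition. \qed

\section{The upper bound, Part II}\label{sec:weyl}

Throughout this section $g\in\{2,3\}$.

\begin{proposition}\label{prop:weyl}
There is an absolute constant $\kappa>0$ such that
\[
\sum_{\substack{M<m\le M'\\(m,qQ)=1}}W(m)\ll M^{1-\kappa}
\]
for $M'\le2M$, $h,q\le M^\kappa$ and all $n_0$. In particular, the set of integers coprime to $Q$ is $(\kappa/10)$-regular.
\end{proposition}

\subsection{Passage to the complementary divisor}
Let $\theta$ be a sufficiently small positive absolute constant, and let $M$ be large. Suppose that
\[
qQ\mid q_1,\qquad(m_0,qQ)=1,\qquad h,q_1\le M^\theta .
\]
For a root $\nu$ of $F$ modulo $m$, put $\phi(m,\nu)=e(h\bar q\nu/m)$ if $M<m\le M'$ and $m\equiv m_0\pmod{q_1}$. Put $\phi(m,\nu)=0$ for all other $m$. Let $\Psi(m)=m\prod_{p\mid m}(1+1/p)$. We shall prove that
\be\label{goal}
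\Sigma:=\sum_{m,\nu}\frac{\phi(m,\nu)}{\Psi(m)}\ll M^{-\theta/2+o(1)} .
\ee

This implies the proposition with $\kappa=\theta/5$. Indeed,
\[
W(m)=e\Big(\frac{hn_0\bar m}q\Big)\sum_{\nu}e\Big(\frac{h\bar q\nu}m\Big),\qquad
1=\frac m{\Psi(m)}\sum_{t\mid m}\frac{\mu^2(t)}t .
\]
Multiply these identities. The terms with $t>M^{\theta/4}$ contribute $O(M^{1-\theta/4+o(1)})$. For each smaller $t$, split the sum into at most $qQ$ classes modulo $q_1=tqQ$, and use \eqref{goal} with partial summation.

For $\xi=(u,v)\in\ZZ^2$ write $F(\xi)=v^gF(u/v)$. A \emph{root lattice of index $m$} is a lattice $\ZZ\xi+m\ZZ^2$, where $\xi$ is primitive and $m\mid F(\xi)$. There are $m^{o(1)}$ of these, and each primitive $\xi$ with $m\mid F(\xi)$ lies in exactly one. When the binary form $F$ is written in a basis of such a lattice, all its coefficients are divisible by $m$. By the divisor bound,
\be\label{few}
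\text{each $\xi$ with $0<|\xi|\le M$ lies in at most $M^{o(1)}$ root lattices.}
\ee
For $(m,Q)=1$ the root lattices are $\Lambda(m,\nu)=\{(u,v):u\equiv\nu v\ (\mathrm{mod}\ m)\}$.

Put $U=M^{1/2+\theta}$, and let $\cU$ be the set of primitive $\xi$ with $|\xi|\le U$. We count its points in $\Lambda(m,\nu)$ in the manner of Greaves \cite{Gr} and Daniel \cite{Dan}. A plane lattice with determinant $\Delta$ and minimum $\lambda$ has $4T^2/\Delta+O(T/\lambda)$ nonzero points of norm at most $T$, for every $T>0$. Also, $t\xi\in\Lambda(m,\nu)$ if and only if $\xi\in\Lambda(m/(m,t),\nu)$. If $\lambda(m,\nu)$ is the minimum of the first lattice, then that of the second is at least $\lambda(m,\nu)/(m,t)$. For $M<m\le2M$, M\"obius inversion thus gives
\begin{align*}
\#(\cU\cap\Lambda(m,\nu))&=\sum_{t\le U}\Big(\mu(t)\frac{4U^2(m,t)}{t^2m}+O\Big(\frac{U\,(m,t)}{t\,\lambda(m,\nu)}\Big)\Big)\\
&=\frac{4U^2}{\zeta(2)\Psi(m)}+O\Big(\frac{UM^{o(1)}}{\lambda(m,\nu)}\Big).
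\end{align*}
Since $\lambda(m,\nu)\ll M^{1/2}$, it follows from \eqref{few} that $\sum_{m,\nu}1/\lambda(m,\nu)\ll M^{1/2+o(1)}$. Grouping the terms according to $m'=|F(\xi)|/m$, we obtain
\be\label{switch}
\frac{4U^2}{\zeta(2)}\Sigma=\sum_\Lambda T(\Lambda)+O(U^2M^{-\theta+o(1)}),
\ee
where $\Lambda$ runs over the root lattices of index $m'\ll U^g/M$, and
\[
T(\Lambda)=\sum_{\xi=(u,v)\in\cU\cap\Lambda}\phi\big(|F(\xi)|/m',\,u\bar v\big).
\]
Here $\bar v$ is the inverse of $v$ modulo $m=|F(\xi)|/m'$, which exists whenever $(m,Q)=1$.

\subsection{Making the index smooth}
If $g=2$, then $m'\ll M^{2\theta}$, and we put $c_1(m')=1$. Now let $g=3$, and put
\[
A=M^{1/3},\qquad G=U/A=M^{1/6+\theta},\qquad Y_1=G^{3/1000}.
\]
Let $\cD_1$ be the set of products of $999$ distinct primes from $(Y_1,2Y_1]$, and let
\[
Z_1=\sum_{d\in\cD_1}\frac{\rho(d)}d,\qquad c_1(m')=\frac1{Z_1}\#\{d\in\cD_1:d\mid m'\}.
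\]
By Lemma \ref{lem:rho} (i), $Z_1\asymp(\log M)^{-999}$, so $c_1(m')\le M^{o(1)}$. Recall that $m'\ll G^3=Y_1^{1000}$. Hence, for either value of $g$,
\be\label{smooth}
c_1(m')\ne0\ \Longrightarrow\ \text{no prime power dividing $m'$ exceeds }M^{1/400}.
\ee

\begin{lemma}\label{lem:cover}
We have $\sum_\Lambda(c_1(m')-1)T(\Lambda)\ll U^2M^{-\theta/2+o(1)}$.
\end{lemma}

The proof uses no oscillation of $\phi$. After Cauchy's inequality, one variable is recovered as the vector product of two others, as in Heath-Brown's work \cite{HB2} on $x^3+2y^3$.

\begin{proof}
We may assume that $g=3$. For $\xi=(u,v)$ let $\hat\xi=f_0u-v\vartheta$, an algebraic integer of norm $f_0^2F(\xi)$. To a pair $(m,\nu)$ with $(m,Q)=1$ attach the ideal $\fa=(m,\vartheta-f_0\nu)$ of $\mathcal O_\KK$. Then $\mathcal O_\KK/\fa\cong\ZZ/m\ZZ$, the ideal determines the pair, and $\xi\in\Lambda(m,\nu)$ if and only if $\hat\xi\in\fa$.

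By the finiteness of the class number and the unit theorem, we may write $\fa\fc=(\alpha)$. Here $\fc$ belongs to a fixed finite set of ideals, and all conjugates of $\alpha$ have size $\asymp A$. Fix $\fc$. For $\xi\in\Lambda(m,\nu)$ with $0<|\xi|\le U$, the number $\gamma=\hat\xi/\alpha$ lies in $\fc^{-1}$ and has conjugates $O(G)$. Put
\[
b(\gamma)=\frac1{Z_1}\#\{\fd:\ N\fd\in\cD_1,\ \gamma\in\fd\fc^{-1}\}-1\ll M^{o(1)} .
\]
If $\xi$ is primitive and $p>D$, then at most one prime ideal above $p$ divides $\hat\xi$, and it has degree one. Hence $b(\gamma)=c_1(m')-1$ for $\xi\in\cU$.

We first show that $b$ is evenly distributed. Identify $\fc^{-1}$ with $\ZZ^3$. Let $\mathcal R$ be a subset of a ball $|\gamma|\ll G$, defined by boundedly many polynomial inequalities of bounded degree. For $q_2\le Y_1$ and any $\gamma_1$,
\be\label{equi}
\sum_{\gamma\in\mathcal R,\ \gamma\equiv\gamma_1\ (\mathrm{mod}\ q_2)}b(\gamma)\ll G^3Y_1^{-1/3}.
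\ee
To see this, note that $(q_2,N\fd)=1$, so the class of $\gamma_1$ meets $\fd\fc^{-1}$ in a coset of $q_2\fd\fc^{-1}$. Being an ideal, this lattice has a basis of vectors of length $\asymp q_2(N\fd)^{1/3}$. By Davenport's lemma \cite{Dav}, the coset has
\[
\frac{\operatorname{vol}\mathcal R}{q_2^3N\fd}+O\Big(\frac{G^2}{(N\fd)^{2/3}}\Big)
\]
points in $\mathcal R$. Likewise the whole class has $q_2^{-3}\operatorname{vol}\mathcal R+O(G^2)$ points in $\mathcal R$. Since $\sum_\fd1/N\fd=Z_1$, the main terms cancel. As $N\fd\asymp G^3/Y_1$, we get \eqref{equi}.

Detect the primitivity of $\xi$ by the sum $\sum_{t\mid u,\,t\mid v}\mu(t)$. By \eqref{few}, the terms with $t>M^{\theta/2}$ contribute $O(U^2M^{-\theta/2+o(1)})$. Let
\[
\Omega_t=\{\hat\xi:\ \xi\in t\ZZ^2,\ |\xi|\le U\}.
\]
It is now enough to prove, for each $t\le M^{\theta/2}$, that
\be\label{var1}
\sum_\alpha\Big|\sum_{0<|\gamma|\ll G,\ \alpha\gamma\in\Omega_t}b(\gamma)\Big|^2\ll A^2G^2M^{o(1)} .
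\ee
For there are $O(A^3)$ numbers $\alpha$, and $(A^5G^2)^{1/2}=U^2M^{-\theta}$.

The coefficient of $\vartheta^2$ in $\alpha\gamma$ is a nondegenerate bilinear form on $\KK$, and it vanishes when $\alpha\gamma\in\Omega_t$. Write $\alpha$ in the basis dual to that of $\fc^{-1}$, so that this form is the scalar product. Since $\mathcal O_\KK/\fa$ is cyclic, $\alpha$ is a primitive element of the lattice $\fc$. Hence $\alpha=\varrho\,\ba$, where $\ba\in\ZZ^3$ is primitive and $\varrho$ lies in a fixed finite set of rationals. Fix $\varrho$, extend the outer sum in \eqref{var1} to all primitive $\ba$ with $|\ba|\ll A$, and expand the square as a sum over $\gamma$ and $\gamma'$.

The pairs in which $\gamma$ and $\gamma'$ are multiples of one primitive vector $\gamma_0$ contribute
\[
\ll M^{o(1)}\sum_{0<|\gamma_0|\ll G}\Big(\frac G{|\gamma_0|}\Big)^2\frac{A^2}{|\gamma_0|}\ll A^2G^2M^{o(1)} .
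\]
For every other pair, $\ba=\pm(\gamma\times\gamma')/j_0$, where $j_0$ is the greatest common divisor of the coordinates of $\gamma\times\gamma'$.

Put $J=G^4/A^2=M^{4\theta}$. If $j_0>J$, then the primitive normal $\mathbf n$ of $\gamma,\gamma'$ satisfies $|\mathbf n|\ll G^2/J$. The lattice $\mathbf n^\perp$ has two independent vectors of norm $O(G)$, and so it has $O(G^2/|\mathbf n|)$ points of that size. The number of pairs with $j_0>J$ is therefore
\be\label{bigj}
\ll\sum_{0<|\mathbf n|\ll G^2/J}\frac{G^4}{|\mathbf n|^2}\ll\frac{G^6}J=A^2G^2 .
\ee

Fix the sign. For $j\mid j_0$, let $\chi(j)$ be $1$ if the vector $\ba=\pm(\gamma\times\gamma')/j$ satisfies the bound for $|\ba|$ and the conditions $\alpha\gamma,\alpha\gamma'\in\Omega_t$. Let $\chi(j)$ be $0$ otherwise. Then
\[
\chi(j_0)=\sum_{jj'\mid j_0}\mu(j')\chi(j).
\]
By \eqref{bigj}, we may restrict this sum to $jj'\le J$, with a total error $O(A^2G^2M^{o(1)})$. Now fix $j$, $j'$ and $\gamma'$. The relations $\ba\cdot\gamma=\ba\cdot\gamma'=0$ hold identically. So the remaining conditions on $\gamma$ are congruences to a modulus $O(jj't)$, together with boundedly many polynomial inequalities of bounded degree. By \eqref{equi}, these terms contribute $\ll M^{O(\theta)}G^6Y_1^{-1/3}$ in all. This is $O(A^2G^2)$ for small $\theta$, and \eqref{var1} follows.
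\end{proof}

\subsection{Cancellation on a lattice of smooth index}

\begin{lemma}\label{lem:plane}
Let $\Lambda$ be a root lattice of index $m'\ll U^g/M$, with $c_1(m')\ne0$ and with minimum at least $M^{-\theta}\sqrt{m'}$. Then
\[
T(\Lambda)\ll M^{2\theta-\kappa_1}U^2/m',
\]
where $\kappa_1>0$ is an absolute constant that does not depend on $\theta$.
\end{lemma}

\begin{proof}
Take a reduced basis $\mathbf e_1,\mathbf e_2$ of $\Lambda$. Then $|\mathbf e_i|\ll M^\theta\sqrt{m'}$. The points $k_1\mathbf e_1+k_2\mathbf e_2$ of norm at most $U$ have $|k_1|,|k_2|\le K$, where
\[
K\asymp UM^\theta/\sqrt{m'},\qquad M^{1/4}\le K\le M .
\]
Write $T(\Lambda)=\sum\Phi(k_1,k_2)$, where $\Phi$ vanishes at the points outside $\cU$. It suffices to save an absolute power of $K$ over the trivial bound $K^2$.

\smallskip
\emph{Step 1: covering by lines.} Let $Y=K^{1/1000}$ and $B=\lfloor Y^{1/2}\rfloor$. Let $\cD$ be the set of products of $999$ distinct primes from $(Y,2Y]$. Put $c_2(0)=0$, and
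\[
c_2(j)=\Big(\sum_{d\in\cD}\frac1d\Big)^{-1}\#\{d\in\cD:d\mid j\}\qquad(j\ne0).
\]
Then $c_2(j)\le K^{o(1)}$ for $|j|\le K^2$. Over any finite arithmetic progression with common difference at most $Y$, the sum of $c_2(j)-1$ is $O(\max\cD)=O(K/Y)$. Consequently
\[
\sum_{|k_1|,|k_2|\le K}\Big|\sum_{1\le b\le B}\big(c_2(k_2-bk_1)-1\big)\Big|^2\ll K^{o(1)}\Big(BK^2+B^2\cdot BK\cdot\frac KY\Big).
\]
Here, in a term with $b\ne b'$, we fixed one of the $O(BK)$ values of $k_2-b'k_1$ and summed over $k_1$. The right side is $O(BK^{2+o(1)})$, so Cauchy's inequality gives
\be\label{lines}
T(\Lambda)=\frac1B\sum_{1\le b\le B}\ \sum_{|j|\le2bK}c_2(j)\sum_k\Phi(k,j+bk)+O(K^{2+o(1)}B^{-1/2}).
\ee
The inner sum runs over an interval of length at most $K_b=2K/b$.

Let $(u_1,v_1)=\mathbf e_1+b\,\mathbf e_2$. At most one $b$ has $v_1=0$, and we discard it. For every other $b$, only $O(1)$ primes in $(Y,2Y]$ divide $v_1m'$, and we discard the $j$ divisible by one of them. The cost in \eqref{lines} is $O(K^{2+o(1)}/B)$.

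Fix a remaining pair $(b,j)$ with $c_2(j)\ne0$. Then $j=dj'$ with $d\in\cD$ and $|j'|\le Y^2$. Since $f_0,h,q_1\le Y$, there is a prime $\ell$ with
\be\label{ell}
Y<\ell\le2Y,\qquad\ell\,\|\,j,\qquad\ell\nmid f_0hq_1v_1m' .
\ee
We shall save an absolute power of $K$ in the inner sum of \eqref{lines}.

\smallskip
\emph{Step 2: the phase along a line.} The points of the line are
\[
\xi=(u,v)=j\,\mathbf e_2+k(u_1,v_1),
\]
and $\Delta=uv_1-u_1v=\pm jm'$ is constant along it. The conditions $|\xi|\le U$ and $M<|F(\xi)|/m'\le M'$ define $O(1)$ intervals of $k$. On each of them, $m=\pm F(\xi)/m'$ is a polynomial in $k$ with integer coefficients.

Put $E=f_0\Delta^{g-1}$. The form $f_0(uv_1-u_1v)^{g-1}u-v_1^{g-1}F(u,v)$ is divisible by $v$. Hence
\be\label{identity}
Eu=v_1^{g-1}F(u,v)+vP(u,v),
\ee
where $P$ is an integral form of degree $g-1$ with coefficients $O(|(u_1,v_1)|^{g-1})$. For $v\ne0$, dividing by $qEvm/h$ gives
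\be\label{t1t2}
\frac{hu}{qvm}=t_1+t_2,\qquad t_1=\frac{hP(u,v)}{qEm},\qquad t_2=\pm\frac{hm'v_1^{g-1}}{qEv}.
\ee
We have $|(u_1,v_1)|\ll BM^\theta\sqrt{m'}$, $U\ll K\sqrt{m'}$ and $|\Delta|\ge m'K/Y$. Therefore
\[
t_1\ll h(BYM^\theta)^{g-1}/M\ll M^{-1/2}.
\]

For rational $t$, let $\chi_p(t)=e(t')$, where $t'$ has denominator a power of $p$ and $t-t'$ is $p$-integral. Thus $e(t)=\prod_p\chi_p(t)$. Suppose that $\xi$ is primitive and $m\equiv m_0\pmod{q_1}$. Then $(m,qv)=1$, and \eqref{t1t2} gives
\[
e\Big(\frac{hu\,\overline{qv}}m\Big)=\prod_{p\mid m}\chi_p(t_1+t_2)=e(t_1)\prod_{p\nmid m}\chi_p(-t_1)\prod_{p\mid m}\chi_p(t_2).
\]
The factors on the right with $p\nmid qE$ are equal to $1$. Also, $\gcd(u,v)$ always divides $\Delta$.

For $p\mid q_1E$, define $\Phi_p(k)=0$ if $p\mid\gcd(u,v)$, or if $m\not\equiv m_0$ modulo the power of $p$ in $q_1$. Otherwise put
\[
\Phi_p(k)=\begin{cases}\chi_p(-t_1)&\text{if }p\nmid m,\\ \chi_p(t_2)&\text{if }p\mid m.\end{cases}
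\]
In the second case $p\nmid Q$, and so $p\nmid v$. It follows that the power of $p$ in $q_1E$ is a period of $\Phi_p$. On each of our intervals,
\[
\Phi(k,j+bk)=\prod_{p\mid q_1E}\Phi_p(k)+O(M^{-1/2}).
\]

\smallskip
\emph{Step 3: differencing.} By \eqref{ell}, $\ell^{g-1}\,\|\,q_1E$. If $\ell\nmid vm$, then $t_1+t_2$ is $\ell$-integral, so $\chi_\ell(-t_1)=\chi_\ell(t_2)$. Thus, whenever $\ell\nmid v$,
\[
\Phi_\ell(k)=\chi_\ell(t_2)=e\big(h'\bar v/\ell^{g-1}\big),
\]
where $h'$ is independent of $k$ and $\ell\nmid h'$. As $v$ is linear in $k$, with slope $v_1$ prime to $\ell$, the function $\Phi_\ell$ satisfies condition (b) of Lemma \ref{lem:vdc} with $\iota=g-1$.

Every prime power dividing $j$ is at most $2Y^3$. By \eqref{smooth}, every prime power dividing $m'$ is at most $Y^{10}$. So each $\Phi_p$ has period at most $K^{1/10}$, while $q_1|E|\le K^{11}$. Multiplying greedily, we can arrange the $\Phi_p$ with $p\ne\ell$ into at most $40$ groups, each with a period prime to $\ell$ and at most $K^{2/5}\le K_b^{1/2}$. Apply Lemma \ref{lem:vdc} with $K_b$ in place of $K$, with $s=40$ and $\kappa=1/1001$. It bounds the inner sum in \eqref{lines} by $O(K_b^{1-\kappa_2})$, where $\kappa_2>0$ is absolute. This proves the lemma.
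\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weyl}]
By \eqref{switch} and Lemma \ref{lem:cover},
\[
U^2|\Sigma|\ll\sum_\Lambda c_1(m')|T(\Lambda)|+U^2M^{-\theta/2+o(1)} .
\]
Each $\Lambda$ has $O(U^2/m')$ points in $\cU$, since these points either span the plane or number at most two. By \eqref{few}, there are $O(M_1M^{-2\theta+o(1)})$ root lattices with $M_1\le m'<2M_1$ and minimum less than $M^{-\theta}\sqrt{m'}$. Such lattices contribute $O(U^2M^{-2\theta+o(1)})$ in all. By Lemma \ref{lem:plane}, the others contribute $O(U^2M^{2\theta-\kappa_1+o(1)})$. Taking $\theta\le\kappa_1/3$, we obtain \eqref{goal}.
\end{proof}

\section{Proof of Theorems \ref{thm:lower} and \ref{thm:upper}}\label{sec:end}

Take $\sigma=\sigma(g)$ small enough for Proposition \ref{prop:lower} and, if $g\le3$, for Proposition \ref{prop:upper}. The latter is possible by Proposition \ref{prop:weyl}. Put $c=\sigma/4$. Upper bounds are asserted below only for $g\le3$.

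By Theorem FQ we may assume that $y\ge x^{1/2}$. Let $\eta=\log(z/y)$, so that $\eta\ge(\log x)^{-C-1}$. By Lemma \ref{lem:S},
\[
\eps(y,z)\asymp V(\eta),\qquad V(\eta')\asymp V(\eta)\ \text{ if }\eta'\asymp\eta .
\]
In particular, $V(\eta)\asymp\eps(x,x^2)\asymp1$ when $\eta\asymp\log x$. We may therefore assume that
\[
\eta\le\tfrac1{20}\min(\sigma,\delta)\log x .
\]
For larger $\eta$ the upper bound is trivial, and the lower bound follows by decreasing $z$.

If $y\le x^{1+c}$, apply Proposition \ref{prop:lower} with $I=(x/2,x]$, and Proposition \ref{prop:upper} with $I=(0,x]$.

Suppose that $x^{g-1-c}\le y\le x^{g-\delta}$. For the lower bound we work in $(x/2,x]$. For the upper bound we work in $(x/\log^{C+3}x,\,x]$, which omits at most $xV(\eta)$ integers. Cut the range into intervals $I=(x_1,x_2]$ with
\[
\frac{\min(\eta,1)}{20g}\le\log\frac{x_2}{x_1}\le\frac{\min(\eta,1)}{10g}.
\]
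Then $F(x_1)\le F(n)\le e^{\eta/4}F(x_1)$ for $n\in I$. Put $y'=F(x_1)/z$. Passing to complementary divisors gives
\[
N(I;e^{\eta/4}y',\eta/4)\le N(I;y,\eta)\le N(I;e^{-\eta}y',3\eta).
\]
The two outer quantities satisfy \eqref{local}, with $\delta/2$ and $2C+5$ in place of $\delta$ and $C$. So the first is $\gg|I|V(\eta)$ by Proposition \ref{prop:lower}, and the last is $\ll|I|V(\eta)$ by Proposition \ref{prop:upper}. Summing over $I$ completes the proof. \qed

\end{document}
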